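\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\N}{\mathbb N}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\bp}{\mathbf p}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\Sk}{\mathcal S}
\newcommand{\Fk}{\mathcal F}
\newcommand{\Hk}{\mathcal H}
\newcommand{\Kk}{\mathcal K}
\newcommand{\Nk}{\mathcal N}
\newcommand{\Wk}{\mathcal W}
\newcommand{\Zk}{\mathcal Z}
\newcommand{\st}[1]{\langle #1\rangle}
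\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Id}{Id}

\begin{document}
\title{Absolute continuity of typical self-similar measures in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix distinct vectors $t_1,\dots,t_k\in\R^d$, $d\ge1$, and consider systems of contracting similarities $g_i(x)=A_ix+t_i$. We prove that for $(A_1,\dots,A_k)$ outside a set of Hausdorff codimension at least one, every self-similar measure of similarity dimension greater than $d$ is absolutely continuous, with a density in a fractional Sobolev space. For $d\ge3$ this solves a problem stated by Solomyak and \'Spiewak. On the complex plane we obtain the sharp bound $2k-2$ for the dimension of the exceptional set. On the line and the plane we find the exact range of $q$ for which the density is typically in $L^q$. The absolute continuity result extends to all non-degenerate analytic families with irreducible linear parts. Its proof needs no convolution structure, transversality or spectral gap.
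\end{abstract}
\maketitle

\section{Introduction and main results}

A self-similar measure on $\R^d$ is singular if its similarity dimension is less than $d$. In the super-critical case, when the similarity dimension exceeds $d$, one expects absolute continuity unless the parameters are special. Two methods have been used to prove this for typical parameters. The transversality method rests on a hypothesis that can be verified only in part of the parameter space. Shmerkin's method \cite{Sh14} reaches the whole super-critical region, but requires the measure to be a convolution. Saglietti, Shmerkin and Solomyak \cite{SSS} on the line, and Solomyak and \'Spiewak \cite{SS} on the plane, applied it to non-homogeneous systems by exploiting the commutativity of the linear parts. The paper \cite{SS} leaves three questions open: the case $d\ge3$, the dimension of the exceptional set, and the regularity of the density. We address all three by a different method.

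\subsection{Absolute continuity of self-similar measures}

Let $\Sk_d=\{rO:0<r<1,\ O\in O(d)\}$. Given maps $g_i(x)=A_ix+t_i$ with $A_i=r_iO_i\in\Sk_d$, $1\le i\le k$, and a probability vector $\bp=(p_1,\dots,p_k)$, the \emph{self-similar measure} is the unique probability measure with $\nu=\sum_ip_i\,g_i\nu$. Throughout, $k\ge2$ and all $p_i>0$. The \emph{similarity dimension} is
\[
s=\frac{H(\bp)}{\chi},\qquad H(\bp)=-\sum_ip_i\log p_i,\qquad \chi=-\sum_ip_i\log r_i .
\]
We call $\nu$ \emph{regular} if, for some $\gamma>0$ and $q>1$, it is absolutely continuous with density in the Sobolev space $W^{\gamma,q}(\R^d)$, and $|\widehat\nu(\xi)|=O(|\xi|^{-\gamma})$. Put $\D_*=\{\lam\in\C:0<|\lam|<1\}$, viewed as a subset of $\Sk_2$.

\begin{thm}\label{thm:main}
Fix $d\ge1$ and distinct $t_1,\dots,t_k\in\R^d$. There is a set $E\subset\Sk_d^k$ with
$\dim_HE\le\dim\Sk_d^k-1$
such that, for all $(A_1,\dots,A_k)\notin E$ and all $\bp$ with $s>d$, the measure $\nu$ is regular. If $d=2$, one can take $\dim_H(E\cap\D_*^k)\le2k-2$.
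\end{thm}

The main theorem of \cite{SS} is the assertion that, for $d=2$, fixed $\bp$, and Lebesgue almost every super-critical point of $\D_*^k$, the measure is absolutely continuous. The bound $2k-2$ cannot be lowered in general, see Remark \ref{rem:sharp}. In low dimensions we also determine the integrability of the density.

\begin{thm}\label{thm:Lq}
Let $d\in\{1,2\}$ and fix distinct $t_1,\dots,t_k\in\R^d$. Let the linear parts range over $\Sk_1^k$ if $d=1$ and over $\D_*^k$ if $d=2$. Outside a set of Hausdorff dimension at most $dk-1$, the following holds for all $\bp$ with $s>d$ and all $q\in(1,\infty)$. The measure $\nu$ has a density in $L^q$ if and only if
\begin{equation}\label{eq:threshold}
\sum_{i=1}^kp_i^q\,r_i^{-d(q-1)}<1,
\end{equation}
and in that case the density is in $W^{\gamma,q}$ for some $\gamma>0$.
\end{thm}

\subsection{Analytic families}

Theorem \ref{thm:main} is a special case of a general result. Let $\K$ be $\R$ or $\C$, let $\kappa=\dim_\R\K$, and let $U\subset\K^m$ be open and connected. An \emph{analytic family} consists of maps $g_{i,\theta}(x)=A_i(\theta)x+t_i(\theta)$, $\theta\in U$, of the following kind. If $\K=\R$, then $d$ is arbitrary, and $A_i:U\to\Sk_d$ and $t_i:U\to\R^d$ are real-analytic. If $\K=\C$, then $\R^d=\C$, and $A_i:U\to\D_*$ and $t_i:U\to\C$ are holomorphic. The coding map is
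\[
X_\theta(\om)=\lim_{n\to\infty}g_{\om_1,\theta}\circ\dots\circ g_{\om_n,\theta}(0),\qquad\om\in\Om=\{1,\dots,k\}^\N .
\]
As in \cite{H14,HRd}, the family is \emph{non-degenerate} if for $\om\ne\om'$ the function $\theta\mapsto X_\theta(\om)-X_\theta(\om')$ is not identically zero. A parameter is \emph{irreducible} if the $A_i(\theta)$ have no common invariant real subspace other than $\{0\}$ and $\R^d$. The $L^q$ dimension of $\nu$ is
\[
\dim_q\nu=\liminf_{n\to\infty}\frac{-\log\sum_D\nu(D)^q}{(q-1)n},
\]
where $D$ runs over dyadic cubes of side $2^{-n}$ and logarithms are in base $2$.

\begin{thm}\label{thm:family}
For every non-degenerate analytic family there is a set $E\subset U$ with $\dim_HE\le\kappa(m-1)$ such that, for all irreducible $\theta\in U\setminus E$ and all $\bp$ with $s>d$, the self-similar measure $\nu=\nu_\theta^\bp$ is regular. If moreover $1<q<q_0$ and $\dim_{q_0}\nu=d$, then its density is in $W^{\gamma,q}$ for some $\gamma>0$.
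\end{thm}

In particular, the exceptional set of a one-parameter family has dimension zero. An example is $\{rO_ix+t_i\}$, $r\in(0,1)$, for \emph{any} irreducible tuple $(O_i)$ and any distinct $t_i$.

\begin{rem}\label{rem:limits}
For $d\ge3$ we do not determine the optimal codimension in Theorem \ref{thm:main}, nor do we prove the analogue of Theorem \ref{thm:Lq}. Theorem \ref{thm:family} only reduces the latter to computing $\dim_q\nu$. In the generality of Theorem \ref{thm:family} the criterion \eqref{eq:threshold} is false. Take the maps $rz+j$, $1\le j\le9$, and $\sqrt{-1}\,rz+10$ on $\C$, with equal weights. For $\frac13<r<\frac45$, \eqref{eq:threshold} holds with $q=2$. But an $O(r^n)$-neighbourhood of a real segment has mass at least $0.9^n$, which is not $O(r^{n/2})$. So there is no $L^2$ density.
\end{rem}

\subsection{Background}

Almost sure absolute continuity of Bernoulli convolutions was proved by Solomyak \cite{So95} using transversality, and Peres and Schlag \cite{PS} added estimates for Sobolev norms and exceptional sets. For the present state of that method see \cite{BSSS} and the recent work of Chandra and Solomyak \cite{ChS}. Those papers allow non-linear maps and Gibbs measures, but assume transversality.

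For homogeneous systems, Shmerkin \cite{Sh14} combined Hochman's theorem \cite{H14} with the Erd\H{o}s--Kahane estimate and obtained an exceptional set of dimension zero. This was followed by regularity of densities and the complex case \cite{ShS1,ShS2}, the sharp $L^q$ range on the line \cite{Sh19}, and homogeneous systems in $\R^d$, $d\ge3$ \cite{So25}. For non-homogeneous systems, the results of \cite{SSS,KO,SS} hold for almost every parameter and $d\le2$. Kittle and Kogler \cite{KK26} have since shown that an absolutely continuous self-similar measure has a density in $L^q$ for some $q>1$.

For non-commuting rotations in $d\ge3$, Lindenstrauss and Varj\'u \cite{LV} proved absolute continuity under a spectral gap assumption when the contraction ratios are close to $1$. Kittle and Kogler \cite{KK24} gave a sufficient condition that produces explicit examples in every dimension. Neither result covers the super-critical region.

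\subsection{Strategy of the proof}

The graphs of the functions $\theta\mapsto X_\theta(\om)$ form a random family of curves. If the curves through a typical point have many different slopes, then moving $\theta$ mixes the pieces of $\nu$ and should smooth it. So we study the law of the derivative $Y=\partial_\theta X$ conditioned on $X$.

By Hochman's theorem we may assume $\dim\nu=d$. In Section \ref{sec:jets} we show that, off a small set of parameters, $Y$ is not a function of $X$: otherwise the same would hold for all higher derivatives, which is impossible when $s>d$. In Section \ref{sec:model} we use irreducibility to show that the conditional law of $Y$ is spread out in all directions, and we approximate it by a model that is stable under perturbations. In Section \ref{sec:fourier} we deduce that the model has power Fourier decay at most frequencies. This gives a small power gain for a Littlewood--Paley piece of $\nu_\theta$, for most $\theta$. A small gain suffices, because full dimension makes all the losses smaller still. Section \ref{sec:ac} contains the covering argument, and Section \ref{sec:Lq} proves Theorem \ref{thm:Lq}.

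Several ideas have precedents. The distribution of slopes along a fibre is central in \cite{Led,Ts01}, and the heuristic above is the one behind the absolute continuity of measures with independent decompositions into curves \cite{DR}. Littlewood--Paley pieces were used in this subject in \cite{PS}. Lemma \ref{lem:flat} is a finite-scale version of estimates of Kaufman, Tsujii and Khalil \cite{Kau,Ts15,Kh}, and its proof is related to the multi-scale central limit argument of \cite{H14}. Section \ref{sec:Lq} is an entropy version of Shmerkin's argument \cite{Sh19}. It uses the induction over projections of Corso and Shmerkin \cite{CS} and a worst-case spectrum as in Shmerkin and Usuki \cite{SU}, who compute $L^q$ dimensions of planar non-homogeneous measures under a Diophantine condition on the rotations.

\section{Preliminaries}

\subsection{Notation}

Let $T$ be the shift on $\Om$ and $\PP=\bp^\N$. We regard $X=X_\theta$ as a random variable on $(\Om,\PP)$, with law $\nu$. For a finite word $w$ we write $g_w$, $A_w=r_wO_w$ and $p_w$ for the corresponding compositions and products, and $[w]$ for the cylinder. The prefix of $\om$ of length $j$ is $\om|_j$. The series $X_\theta(\om)=\sum_jA_{\om|_{j-1}}t_{\om_j}$ converges uniformly in a complex neighbourhood of each $\theta$. Hence it is analytic in $\theta$, and all its derivatives are continuous in $(\theta,\om)$. For $\K=\C$, derivatives are complex derivatives.

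Our arguments are local, and constants are uniform for $(\theta,\bp)$ in a compact set. On such a set $0<r_-\le r_i\le r_+<1$. We fix a closed ball $B$, centred at $0$ and of radius at least $\sqrt d/r_-$, with $g_iB\subset B$ for all $i$.

For real $n\ge0$, let $W_n$ be the set of words $w$ with $r_w\le2^{-n}$ that have no proper prefix with this property. Then $r_w\ge r_-2^{-n}$, and $|w|$ is comparable to $n$ for $n\ge1$. Each $\om$ has a unique prefix $\om\st n\in W_n$. Under $\PP$, the rest of the sequence is independent of this prefix and has law $\PP$.

We put $\widehat\mu(\xi)=\int e^{i\langle\xi,x\rangle}d\mu(x)$. For a measure $\mu$ of mass at most $1$ on $\R^j$, Plancherel's theorem gives
\begin{equation}\label{eq:planch}
\int_{|\xi|\le4/\delta}|\widehat\mu(\xi)|^2\,d\xi=O\Big(\delta^{-j}\sup_x\mu(B(x,\delta))\Big).
\end{equation}

\subsection{Entropy of jets}

For a bounded random vector $Z$, let $Z_{(n)}$ be the dyadic cube of side $2^{-n}$ containing it, and let $H(Z;n)=H(Z_{(n)})$ be its Shannon entropy. We use the same notation for the law of $Z$, and write $I$ for mutual information. If $Z'$ is within $K2^{-n}$ of a $K$-Lipschitz function of $Z$, then $H(Z'_{(n)}|Z_{(n)})=O(\log(2+K))$. We use this without comment.

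Let $J^j=(\partial_\theta^\alpha X)_{|\alpha|\le j}$, and $J^{j,v}=(J^j,\partial_vJ^j)$ for $v\in\K^m$, $|v|\le2$. We call these random vectors \emph{jets}; in particular $X=J^0$. Multiplication by $A_w(\theta)$ induces a linear map $M_w$ on jets, whose inverse is induced by $A_w(\theta)^{-1}$. A derivative of order $j$ of $A_w^{\pm1}$ is a sum of $|w|^j$ products of norm $O(r_w^{\pm1})$. So every jet $Z$ satisfies, for non-empty $w$,
\begin{equation}\label{eq:jet}
Z(w\om)=z_w+M_wZ(\om),\qquad\|M_w^{\pm1}\|\le C|w|^Cr_w^{\pm1}.
\end{equation}

\begin{lem}\label{lem:entropy}
Let $Z,Z'$ be jets and $n\ge2$.
\begin{enumerate}
\item[(i)] $H(Z_{(n)},Z'_{(n+n')})\ge H(Z;n)+H(Z';n')-O(\log n)$ for all $n'\ge0$.
\item[(ii)] The limit $\dim Z=\lim_nH(Z;n)/n$ exists, and $H(Z;n)\le n\dim Z+O(\log n)$.
\item[(iii)] Changing $\bp$ by $O(n^{-2})$ changes $H(Z;n)$ by $O(1)$.
\item[(iv)] If $\dim Z>a$ at some $(\theta,\bp,v)$, then there is $n_0$ such that $H(Z;n)\ge an$ for all $n\ge n_0$, throughout a neighbourhood of that point.
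\end{enumerate}
\end{lem}

\begin{proof}
With $w=\om\st n$ we have $H(Z'_{(n+n')}|Z_{(n)})\ge H(Z'_{(n+n')}|w)-H(Z_{(n)}|w)$. By \eqref{eq:jet}, the first term is at least $H(Z';n')-O(\log n)$ and the second is $O(\log n)$. This proves (i). Iterating (i) with $Z'=Z$ gives
\begin{equation}\label{eq:super}
H(Z;N)\ge\lfloor N/n\rfloor\big(H(Z;n)-C\log n\big),
\end{equation}
which implies (ii). For (iii), $Z$ is within $2^{-n}$ of a function of the first $O(n)$ letters, and the law of these letters changes by $O(1/n)$ in total variation. Fano's inequality gives the claim. For (iv), choose $n$ for which $H(Z;n)-C\log n-an$ is large. For this fixed $n$, the entropy $H(Z;n)$ changes by $O(1)$ in a small neighbourhood. Now apply \eqref{eq:super}.
\end{proof}

\subsection{Dimension and separation}

\begin{thm}[Feng and Hu {\cite[Theorem 2.8]{FH}}]\label{thm:FH}
Every self-similar measure is exact dimensional, so $\dim X=\dim\nu$, and
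$\chi\dim\nu=H(\bp)-H(\om_1|X)$.
\end{thm}

Let $\Om_n=\{u1^\infty:|u|=n\}$. We consider the following separation condition:
\begin{equation}\label{eq:sep}
\begin{gathered}
\text{there is $c>0$ such that, for infinitely many $n$,}\\
|X(\om)-X(\om')|\ge c^n\ \text{ for all }\om,\om'\in\Om_n\text{ with }\om_1\ne\om_1'.
\end{gathered}
\end{equation}
It implies that the maps $g_u$, $|u|=n$, are exponentially separated for infinitely many $n$, and that the $g_i$ have no common fixed point. So the following is contained in \cite[Theorem 1.5 and Corollary 1.6]{HRd}.

\begin{thm}[Hochman]\label{thm:Hochman}
If the linear parts are irreducible and \eqref{eq:sep} holds, then $\dim\nu=\min\{d,s\}$ for every $\bp$.
\end{thm}

The next lemma is a variant of \cite[Theorem 1.10]{HRd} which includes the holomorphic case.

\begin{lem}\label{lem:small}
Let $f_\iota:U\to\K^N$ be $\K$-analytic functions indexed by a compact metric space $\Kk$. Assume that none is identically zero and that all derivatives are continuous in $(\iota,\theta)$. Let $\Kk_n\subset\Kk$ with $\#\Kk_n\le C^n$. Then the set of $\theta$ with $\min_{\iota\in\Kk_n}|f_\iota(\theta)|^{1/n}\to0$ has Hausdorff dimension at most $\kappa(m-1)$.
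\end{lem}

\begin{proof}
Take such a $\theta$ and let $a_n^j=\min_{\iota\in\Kk_n}\max_{|\alpha|\le j}|\partial^\alpha f_\iota(\theta)|$, using the maximum norm. By analyticity and compactness, $a_n^j$ is bounded below when $j$ is large. So there are $j\ge0$ and a rational $b\in(0,1)$ such that $(a^j_n)^{1/n}\to0$, while $a_n^{j+1}\ge b^n$ infinitely often. Hence, for each $\eps\in(0,b)$ and infinitely many $n$, some coordinate $F$ of some $\partial^\alpha f_\iota$, with $|\alpha|=j$ and $\iota\in\Kk_n$, satisfies
\begin{equation}\label{eq:F}
|F(\theta)|\le\eps^n,\qquad|\partial_iF(\theta)|\ge b^n\quad\text{for some }i.
\end{equation}
Fix $j$, $b$ and a compact cube in $U$, and divide the cube into $O(b^{-\kappa mn})$ cubes of side comparable to $cb^n$, with $c$ small. If a small cube contains a solution of \eqref{eq:F}, then on that cube
\[
|F(\theta)-F(\theta')|\ge\tfrac12b^n|\theta_i-\theta'_i|-C\max_{l\ne i}|\theta_l-\theta'_l|.
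\]
So its solutions are covered by $O(b^{-\kappa n}\eps^{-\kappa(m-1)n})$ balls of radius $\eps^n$. Altogether $O(C_1^n\eps^{-\kappa(m-1)n})$ balls suffice for all choices of $F$ and $i$, with $C_1$ independent of $\eps$. Thus the parameters in question have dimension at most $\kappa(m-1)+\log C_1/\log(1/\eps)$. Let $\eps\to0$, and take the union over $j$, $b$ and countably many cubes.
\end{proof}

Applied to $X(\om)-X(\om')$, $\om_1\ne\om'_1$, the lemma shows that in a non-degenerate family \eqref{eq:sep} holds outside a set of dimension at most $\kappa(m-1)$.

\section{Excluding parameters with a degenerate derivative}\label{sec:jets}

In Sections \ref{sec:jets}--\ref{sec:ac} we work with a non-degenerate analytic family.

\begin{prop}\label{prop:jets}
The set of $\theta$ for which some $\bp$ satisfies $s>d$ and $\dim X=\dim J^1=d$ has Hausdorff dimension at most $\kappa(m-1)$.
\end{prop}

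\begin{proof}
\emph{Step 1: high jets have dimension at least $s$.} Fix $\theta$. By non-degeneracy and compactness, there are $K$ and $c>0$ such that $|J^K(\om)-J^K(\om')|\ge c$ whenever $\om_1\ne\om_1'$. By \eqref{eq:jet}, it follows that $|J^K(\om)-J^K(\om')|\ge n^{-C}2^{-n}$ whenever $\om\st n\ne\om'\st n$ and $n\ge2$. So $J^K_{(n)}$ leaves $n^{O(1)}$ possibilities for $\om\st n$. Since $H(\om\st n)=sn+O(1)$ by Wald's identity, $\dim J^K\ge s$.

Let $\Zk_j$ be the set of $(\theta,\bp)$ with $\dim X=\dim J^j=d$. By Step 1, each pair in the statement lies in $\Zk_j\setminus\Zk_{j+1}$ for some $j\ge1$. By the Lindel\"of property it is enough to prove the following: each point of $\Zk_j\setminus\Zk_{j+1}$ has a neighbourhood $\Nk$ such that the projection of $\Zk_j\cap\Nk$ to $U$ has dimension at most $\kappa(m-1)$.

\emph{Step 2: a forbidden cone.} At the given point $\dim J^{j+1}>\dim J^j=d$. By subadditivity of conditional entropy, $\dim J^{j,e}>d+4\eta$ for some $\eta>0$ and some coordinate vector $e$, say the first. By Lemma \ref{lem:entropy}(iv) there are $\Nk$ and $a\in(0,1)$ such that, on $\Nk$, for $|v-e|\le a$ and large $n$,
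\begin{equation}\label{eq:lower}
H(J^{j,v};n)\ge(d+4\eta)n,\qquad H(X;n)\ge(d-\eta)n.
\end{equation}
We claim that for large $n$ there are no $(\theta,\bp),(\theta',\bp')\in\Zk_j\cap\Nk$ with
\begin{equation}\label{eq:cone}
\theta'=\theta+zv,\quad z\in\K,\quad2^{-n-1}\le|z|\le2^{-n},\quad|v-e|\le a,\quad|\bp-\bp'|\le n^{-2}.
\end{equation}
Suppose there are. Write $J,X$ for $J^j_\theta,X_\theta$ and $J',X'$ for $J^j_{\theta'},X_{\theta'}$. We compute all entropies with $\bp$; by Lemma \ref{lem:entropy}(iii), passing from $\bp'$ to $\bp$ costs $O(1)$. We have $X'=X+z\partial_vX+O(2^{-2n})$, and $j\ge1$, so $J$ determines $X'$ up to $O(2^{-2n})$. By Lemma \ref{lem:entropy}(ii) and \eqref{eq:lower},
\[
H((J,J');2n)\le H(J;2n)+\big[H(J';2n)-H(X';2n)\big]+O(1)\le(2d+2\eta)n+O(\log n).
\]
On the other hand, $(J'-J)/z=\partial_vJ+O(2^{-n})$. So $(J,J')_{(2n)}$ determines $J^{j,v}_\theta$ up to $O(2^{-n})$. By Lemma \ref{lem:entropy}(i) and \eqref{eq:lower},
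\[
H((J,J');2n)\ge H(J^{j,v}_\theta;n)+H(X;n)-O(\log n)\ge(2d+3\eta)n-O(\log n).
\]
This contradiction proves the claim.

\emph{Step 3: counting.} Shrink $\Nk$ so that only large $n$ can occur in \eqref{eq:cone}. Write $\theta=(\theta_1,\theta^\perp)$. Given $N$, partition the probability vectors into $O(N^{2k})$ sets of diameter at most $N^{-2}$, and the range of $\theta^\perp$ into $O(2^{\kappa(m-1)N})$ sets of diameter at most $a2^{-N}$. Two points of $\Zk_j\cap\Nk$ that lie in the same cell of both partitions satisfy $|\theta_1-\theta_1'|\le2^{-N}$. Otherwise \eqref{eq:cone} would hold with $z=\theta_1'-\theta_1$ and some $n\le N$. So the projection is covered by $O(N^{2k}2^{\kappa(m-1)N})$ balls of radius $2^{1-N}$.
\end{proof}

\section{A model for the fibre measures}\label{sec:model}

Call $(\theta,\bp)$ \emph{good} if $\theta$ is irreducible and $\dim X=d<\dim J^1$. In this section and the next we fix a good pair $(\theta_0,\bp_0)$.

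\subsection{The derivative along a fibre}

For a coordinate vector $e$, put $Y=\partial_eX$ and $\dot g_i(x)=(\partial_eA_i)x+\partial_et_i$. Differentiating $X=g_{\om_1}(X\circ T)$ gives
\begin{equation}\label{eq:Y}
Y=\dot g_{\om_1}(X\circ T)+A_{\om_1}Y\circ T=\sum_{j\ge1}A_{\om|_{j-1}}\dot g_{\om_j}(X\circ T^j).
\end{equation}

\begin{lem}\label{lem:cov}
There is a coordinate vector $e$ such that, at $(\theta_0,\bp_0)$, the matrix $\Cov(Y|X)$ is almost surely positive definite.
\end{lem}

\begin{proof}
Suppose that $J^1$ is almost surely a function of $X$. Let $N=\lceil n/\chi\rceil$ and $u=\om|_N$. The chain rule gives $H(u|X)=NH(\om_1|X)$, so $I(u;X)=Nd\chi$ by Theorem \ref{thm:FH}. Also $H(J^1_{(n)}|u)=o(n)$, by \eqref{eq:jet} and the bound $\E|n+\log r_u|=O(\sqrt n)$. Hence
\[
H(J^1;n)\le I(u;X)+H(J^1_{(n)}|u)=dn+o(n),
\]
contrary to $\dim J^1>d$. So for some $e$ the derivative $Y$ is not a function of $X$.

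Let $V=V(\om)$ be the range of $\Cov(Y|X)$. Conditioning on $(X,\om_1)$ is the same as conditioning on $(X\circ T,\om_1)$. So by \eqref{eq:Y}, the range of $\Cov(Y|X,\om_1)$ is $O_{\om_1}(V\circ T)$. By the law of total covariance this space is almost surely contained in $V$. The two spaces have the same expected dimension, so they are almost surely equal.

Let $\Pi$ be the orthogonal projection onto $V$, and $\overline\Pi=\E\Pi$. We have shown that
\[
\E\big(\Pi\,\big|\,\om|_N\big)=O_{\om|_N}\overline\Pi\,O_{\om|_N}^{-1}.
\]
By martingale convergence, $\|\Pi\|=\|\overline\Pi\|$ almost surely in the Hilbert--Schmidt norm. Therefore $\E\|\Pi-\overline\Pi\|^2=0$. So $V$ is a constant subspace, invariant under all $O_i$. It is not $\{0\}$, so it is $\R^d$.
\end{proof}

\subsection{Continuous kernels}

Fix $e$ as in Lemma \ref{lem:cov}. A \emph{kernel} is a Borel map $\pi=(\pi_1,\dots,\pi_k)$ from $\R^d$ to the closed simplex of probability vectors. Given $\pi$, $\theta$ and $x\in\R^d$, write $x_j=g_{\om|_j}^{-1}x$, and define a probability measure and a function on $\Om$ by
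\[
\mu_x[\om|_N]=\prod_{j=1}^N\pi_{\om_j}(x_{j-1}),\qquad
S_x(\om)=\sum_{j\ge1}A_{\om|_{j-1}}\dot g_{\om_j}(\overline{x_j}),
\]
where $\overline y$ is the point of $B$ nearest to $y$. The function $S_x$ does not depend on $\pi$, and it is bounded uniformly in $x$. Let $\Gamma(x)$ be the least eigenvalue of the covariance matrix of $S_x$ under $\mu_x$. If $\pi$ is continuous, then $\Gamma$ is continuous in $(\theta,x)$.

At $(\theta_0,\bp_0)$ consider the kernel $\pi^0_i(x)=\PP(\om_1=i|X=x)$. For this kernel and $\nu$-almost every $x$, the measure $\mu_x$ is the conditional law of $\om$ given $X=x$, and $S_x=Y$ holds $\mu_x$-almost surely. So the corresponding function $\Gamma^0$ is positive $\nu$-almost everywhere.

\begin{prop}\label{prop:model}
For every $\eps>0$ there is $c_0>0$ such that, for every $\eta>0$, there are a continuous positive kernel $\pi$, a constant $c>0$ and a neighbourhood $\Nk$ of $(\theta_0,\bp_0)$ with the following property. For all large $n$ and all $(\theta,\bp)\in\Nk$ there is $G_n\subset W_n$ with $\sum_{w\in G_n}p_w\ge1-2^{-cn}$ such that, for $w\in G_n$ and $x\in g_wB$:
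\begin{enumerate}
\item[(a)] $p_w\le2^{-(d-\eta)n}\mu_x[w]$;
\item[(b)] there are at most $\eps n$ integers $\ell\in[0,n)$ for which the prefix $u\in W_\ell$ of $w$ satisfies $\Gamma(g_u^{-1}x)<c_0$.
\end{enumerate}
\end{prop}

It is important that $c_0$ does not depend on $\eta$.

\begin{proof}
Let $\eps'$ and $\eta'$ be small constant multiples of $\eps$ and $\eta$. We first work at $(\theta_0,\bp_0)$. Choose $c_0$ with $\nu\{\Gamma^0\le2c_0\}<\eps'/2$. For a kernel $\pi$ let
\[
\Delta(\pi)=\E\log\frac{p_{\om_1}r_{\om_1}^{-d}}{\pi_{\om_1}(X)}.
\]
By Theorem \ref{thm:FH}, $\Delta(\pi^0)=-H(\bp)+d\chi+H(\om_1|X)=0$. Mix $\pi^0$ with a small multiple of the uniform vector, and apply the theorems of Lusin and Tietze, keeping the same positive lower bound on the entries. This gives continuous positive kernels $\pi$ with $\Delta(\pi)\to0$ and $\pi\to\pi^0$ in $L^1(\nu)$.

Couple the letters one at a time, and use that under $\pi^0$ each $x_j$ has law $\nu$ when $x$ does. This shows that the total variation distance between the laws of $\om|_N$ for the two kernels has $\nu$-integral at most $N\int\sum_i|\pi_i-\pi_i^0|\,d\nu$. Since $S_x$ is within $O(r_+^N)$ of a function of $\om|_N$, we get $\Gamma\to\Gamma^0$ in measure. So we can fix $\pi$ with
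\[
\Delta(\pi)<\eta',\qquad\nu\{\Gamma\le c_0\}<\eps'.
\]

For a word $u$ of length $M$ and a neighbourhood $\Nk$, define
\[
f_1(u)=\sup\log\frac{p_{u_1}r_{u_1}^{-d}}{\pi_{u_1}(y)},\qquad f_2(u)=\sup\mathbf 1_{\{\Gamma(y)<c_0\}},
\]
where both suprema are over $(\theta,\bp)\in\Nk$ and $y\in g_{u,\theta}B$. By uniform continuity, we can choose $M$ large and $\Nk$ small so that $\E f_1(\om|_M)<\eta'$ and $\E f_2(\om|_M)<\eps'$ for all $\bp$ occurring in $\Nk$. Let $G_n$ be the set of $w\in W_n$ with
\[
\sum_{j=0}^{|w|-M}f_1(w_{j+1}\dots w_{j+M})\le2\eta'|w|,\qquad
\sum_{j=0}^{|w|-M}f_2(w_{j+1}\dots w_{j+M})\le2\eps'|w|.
\]
For a fixed length $|w|$, each sum splits into $M$ sums of bounded independent variables. Hoeffding's inequality, summed over the $O(n)$ possible lengths, gives $\sum_{w\in G_n}p_w\ge1-2^{-cn}$.

Let $w\in G_n$ and $x\in g_wB$. Then $x_j\in B$ for $j\le|w|$, and $x_j\in g_{w_{j+1}\dots w_{j+M}}B$ for $j\le|w|-M$. Hence $\log(p_wr_w^{-d}/\mu_x[w])\le2\eta'|w|+O(M)$, which gives (a). Similarly, $\Gamma(x_j)<c_0$ for at most $2\eps'|w|+M$ indices $j\le|w|$. Each prefix of $w$ lies in $W_\ell$ for $O(1)$ integers $\ell$, so (b) follows.
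\end{proof}

\section{Fourier decay on average}\label{sec:fourier}

\subsection{A flattening lemma}

\begin{lem}\label{lem:flat}
Given $C_0,c_1>0$ and $\eps\in(0,\frac12)$, there are $N\in\N$ and $C$ with the following property. Let $S$ be a random vector in $\R^\kappa$, $\kappa\in\{1,2\}$, and let $(\Fk_\ell)_{\ell\ge0}$ be a filtration with $|S-\E(S|\Fk_\ell)|\le C_02^{-\ell}$ for all $\ell$. At a given sample point, call $\ell$ \emph{deficient} if the inequality $\Cov(S|\Fk_\ell)\ge c_14^{-\ell}\Id$ fails. Let $\Wk$ be an event on which at most $\eps n$ integers in $[0,n)$ are deficient. Then
\[
\int_{|\zeta|\le2^n}\big|\E\big(\mathbf 1_\Wk\,e^{i\langle\zeta,S\rangle}\big)\big|^{2N}d\zeta\le C2^{6\eps n}.
\]
\end{lem}

\begin{proof}
Take $N$ independent copies $S_1,\dots,S_N$, and let $\Fk_\ell$ now denote the product filtration. By \eqref{eq:planch} it suffices to show that for all $x\in\R^\kappa$,
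\begin{equation}\label{eq:flat}
\Pr\Big(\Wk^N\cap\big\{|\textstyle\sum_iS_i-x|\le2^{-n}\big\}\Big)\le C2^{-\kappa n+6\eps n}.
\end{equation}
Put $\alpha=\kappa-\eps$ and
\[
M_\ell=\sum_i\E(S_i|\Fk_\ell),\qquad\Psi_\ell=\big(2^{-\ell}+N^{-1/2}|M_\ell-x|\big)^{-\alpha}.
\]
Call $\ell$ \emph{poor} if it is deficient for more than half of the copies. We claim that there is $C_1\ge1$, depending only on $C_0,c_1,\eps$, such that for every large integer $b$ and all $N\ge N(b)$,
\begin{equation}\label{eq:step}
\E(\Psi_{\ell+b}|\Fk_\ell)\le C_1\,2^{\kappa b\,\mathbf 1_{\{\ell\text{ is poor}\}}}\,\Psi_\ell .
\end{equation}
Condition on $\Fk_\ell$, and put $D=2^\ell N^{-1/2}(M_{\ell+b}-M_\ell)$ and $y=2^\ell N^{-1/2}(x-M_\ell)$. Since $1+|y|\le(1+|D|)(1+|D-y|)$,
\[
\frac{\Psi_{\ell+b}}{\Psi_\ell}=\Big(\frac{1+|y|}{2^{-b}+|D-y|}\Big)^\alpha\le(1+|D|)^\alpha\,V^\alpha,\qquad V:=1+\frac1{2^{-b}+|D-y|}.
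\]
Here $D=N^{-1/2}\sum_iD_i$, where the $D_i$ are independent and centred, and $|D_i|\le C_0$. So every moment of $|D|$ is bounded independently of $b$ and $N$. As $V\le2^{b+1}$, this proves \eqref{eq:step} for poor $\ell$.

If $\ell$ is not poor, then at least half of the $D_i$ have covariance at least $(c_1-C_0^24^{-b})\Id\ge\frac12c_1\Id$. By Taylor's formula, $|\E e^{i\langle\zeta,D\rangle}|\le e^{-c|\zeta|^2}$ for $|\zeta|\le c\sqrt N$, where $c=c(C_0,c_1)>0$. Take $N$ with $c\sqrt N\ge2^b$. Esseen's concentration inequality gives, for $t\ge2^{-b}$,
\[
\Pr(|D-y|\le t)\le Ct^\kappa\int_{|\zeta|\le1/t}|\E e^{i\langle\zeta,D\rangle}|\,d\zeta\le C't^\kappa .
\]
So $\E V^{\kappa-\eps/2}$ is bounded independently of $b$ and $N$, and H\"older's inequality proves \eqref{eq:step}.

Fix $b$ with $C_1\le2^{\eps b}$, and then fix $N$. We may assume $n\ge b$. On $\Wk^N$ at most $2\eps n$ integers in $[0,n)$ are poor. So some residue class $a\in\{0,\dots,b-1\}$ modulo $b$ contains at most $2\eps n/b$ of them, and it is enough to treat each $a$ separately. Let $P_j$ be the number of poor integers among $a,a+b,\dots,a+(j-1)b$. By \eqref{eq:step}, $C_1^{-j}2^{-\kappa bP_j}\Psi_{a+jb}$ is a supermartingale, and its initial value is at most $2^{\kappa b}$. Take $j=\lfloor(n-a)/b\rfloor$. If $|\sum_iS_i-x|\le2^{-n}$, then $\Psi_{a+jb}\ge c(b,N,C_0)2^{\alpha n}$. By Markov's inequality, the event corresponding to $a$ has probability $O(2^{-\alpha n}2^{\eps n}2^{2\kappa\eps n})$. This gives \eqref{eq:flat}.
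\end{proof}

\subsection{Smoothing by a change of parameter}

Fix a radial Schwartz function $\psi$ on $\R^d$ such that $\widehat\psi=1$ on $\{r_-/2\le|\xi|\le2\}$ and $\widehat\psi$ is supported in $\{r_-/4\le|\xi|\le4\}$. Write $\psi_t=t^{-d}\psi(\cdot/t)$. For real $n\ge1$ put
\[
\rho=2^{-n},\qquad\delta=\rho^{3/2},\qquad F_n(\theta,\bp)=\|\psi_\delta*\nu_\theta^\bp\|_1 .
\]
Translating $\psi_\delta$ by a vector $y$ changes it by $O(|y|/\delta)$ in $L^1$. Coupling the first $O(n)$ letters, we obtain
\begin{equation}\label{eq:Lip}
|F_n(\theta,\bp)-F_n(\theta',\bp')|=O\big(|\theta-\theta'|/\delta+n|\bp-\bp'|+2^{-n}\big).
\end{equation}

\begin{prop}\label{prop:smooth}
Let $\eps\in(0,\frac12)$. There is a neighbourhood $\Nk$ of $(\theta_0,\bp_0)$ such that, for all sufficiently small $\sigma>0$, all large $n$ and all $(\theta,\bp)\in\Nk$, the set
\[
\Zk=\{z\in\K:|z|\le\rho,\ F_n(\theta+ze,\bp)\ge2^{-\sigma n}\}
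\]
has Lebesgue measure $|\Zk|\le\delta^\kappa2^{7\eps n}$.
\end{prop}

\begin{proof}
We choose the constants in the following order. Take $c_0$ from Proposition \ref{prop:model}, and $C_0$ with $|S_x|\le C_0/2$ for all $x$. Take $N$ from Lemma \ref{lem:flat} with $c_1=c_0r_-^2$. Put $\eta=\eps/(12N)$, and take $\pi$, $c$, $\Nk$ and $G_n$ from Proposition \ref{prop:model}. Fix $(\theta,\bp)\in\Nk$; all objects below are taken at this point unless indicated otherwise. Suppose that $|\Zk|>\delta^\kappa2^{7\eps n}$.

\emph{Step 1: linearization.} Cover $B$ by $O(\rho^{-d})$ disjoint grid cubes $D$ of side $\rho$. Let $x_D$ be the centre of $D$, and put $G_D=\{w\in G_n:g_w(0)\in D\}$ and $\Wk_D=\bigcup_{w\in G_D}[w]$. By the choice of $B$, we have $x_D\in g_wB$ for $w\in G_D$. So Proposition \ref{prop:model}(a) gives $\sum_{w\in G_D}p_w\le2^{-(d-\eta)n}$.

Let $\nu'$ be the image under $X$ of $\PP$ restricted to $\{\om\st{n/2}\in G_{n/2}\}$. Its mass is at least $1-2^{-cn/2}$. The last inequality, with $n/2$ in place of $n$, shows that balls of radius $2^{-n/2}$ have $\nu'$-measure $O(2^{-(d-\eta)n/2})$. By \eqref{eq:planch} and scaling,
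\begin{equation}\label{eq:L2}
\int_{|\xi|\le4/\delta}|\widehat{g_w\nu'}(\xi)|^2d\xi=O(\rho^{-d}2^{\eta n}),\qquad w\in W_n .
\end{equation}

Let $w\in G_D$, $x=x_D$, $\om=w\om^*$ and $\om'\in[w]$. For $j\le|w|$ the points $x_j$ and $X(T^j\om)$ lie in $B$, at distance $O(\rho/r_{w|_j})$ from each other. Comparing \eqref{eq:Y} with the definition of $S_x$ term by term gives $|Y(\om)-S_x(\om')|=O(n\rho)$. So for $|z|\le\rho$,
\begin{equation}\label{eq:lin}
X_{\theta+ze}(\om)=g_w(X(\om^*))+zS_x(\om')+O(n\rho^2).
\end{equation}
Define
\[
\lam_{D,z}=\sum_{w\in G_D}\frac{p_w}{\mu_x[w]}\int_{[w]}\big(g_w\nu'\text{ translated by }zS_x(\om')\big)\,d\mu_x(\om'),\qquad x=x_D .
\]
These measures have total mass at most $1$, summed over $D$. By \eqref{eq:lin}, and since $\rho^2/\delta=2^{-n/2}$,
\[
F_n(\theta+ze,\bp)\le\sum_D\|\psi_\delta*\lam_{D,z}\|_1+O(2^{-cn/2}+n2^{-n/2}).
\]
The measure $\lam_{D,z}$ is supported in $B(x_D,C\rho)$. The integral of $|\psi_\delta*\lam_{D,z}|$ outside $B(x_D,2C\rho)$ is $O(\delta/\rho)$ times the mass of $\lam_{D,z}$. Inside that ball we use the Cauchy--Schwarz inequality. Thus
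\begin{equation}\label{eq:local}
F_n(\theta+ze,\bp)\le C\rho^{d/2}\sum_D\|\psi_\delta*\lam_{D,z}\|_2+O(2^{-cn/2}+n2^{-n/2}).
\end{equation}

\emph{Step 2: averaging over $\Zk$.} Fix $D$, $x=x_D$, and $\xi$ in the support of $\widehat{\psi_\delta}$. There is a real-linear map $L:\R^d\to\K$, with $LL^t=\Id$, such that $\langle\xi,zy\rangle=|\xi|\langle z,Ly\rangle$ for $z\in\K$ and $y\in\R^d$. Namely, $Ly=\langle\xi,y\rangle/|\xi|$ if $\K=\R$, and $Ly=\xi\bar y/|\xi|$ if $\K=\C$.

We apply Lemma \ref{lem:flat} to $LS_x$ on $(\Om,\mu_x)$, with $\Fk_\ell$ generated by $\om\st\ell$. Given $\om\st\ell=u$, the vector $S_x$ is a constant plus $A_uS_{x'}$, where $x'=g_u^{-1}x$ and the remaining letters have law $\mu_{x'}$. So the bound with $C_02^{-\ell}$ holds, and $\ell$ can be deficient only if $\Gamma(x')<c_0$. By Proposition \ref{prop:model}(b), we can take $\Wk=\Wk_D$. Since $|\xi|$ is comparable to $1/\delta$, and $2\rho|\xi|\le2^n$ for large $n$, the function
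\[
K(z)=\int_{\Wk_D}e^{i\langle\xi,zS_x\rangle}d\mu_x\qquad\text{satisfies}\qquad
\int_{|z|\le2\rho}|K(z)|^{2N}dz=O(\delta^\kappa2^{6\eps n}).
\]
Consider the operator $\mathcal Af(z)=\int_{\Wk_D}f\,e^{i\langle\xi,zS_x\rangle}d\mu_x$ from $L^2(\Wk_D,\mu_x)$ to $L^2(\Zk,dz/|\Zk|)$. The operator $\mathcal A\mathcal A^*$ has integral kernel $K(z-z')$. By Schur's test and H\"older's inequality,
\[
\|\mathcal A\|^2\le\Big(\frac1{|\Zk|}\int_{|z|\le2\rho}|K(z)|^{2N}dz\Big)^{1/(2N)}=O(2^{-\eps n/(2N)}).
\]
Now $\widehat{\lam_{D,z}}(\xi)=\mathcal Af(z)$, where $f$ equals $(p_w/\mu_x[w])\,\widehat{g_w\nu'}(\xi)$ on $[w]$. By Proposition \ref{prop:model}(a), $p_w/\mu_x[w]\le\rho^d2^{\eta n}$. Integrating over $\xi$ and using \eqref{eq:L2}, we get
\[
\frac1{|\Zk|}\int_\Zk\|\psi_\delta*\lam_{D,z}\|_2^2\,dz=O\big(2^{-\eps n/(2N)}\,2^{3\eta n}\rho^d\big)=O\big(2^{-\eps n/(4N)}\rho^d\big).
\]
There are $O(\rho^{-d})$ cubes. So by \eqref{eq:local}, the average of $F_n(\theta+ze,\bp)$ over $\Zk$ is
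\[
O\big(2^{-\eps n/(8N)}+2^{-cn/2}+n2^{-n/2}\big).
\]
If $\sigma<\min\{\eps/(8N),c/2,1/2\}$ and $n$ is large, this contradicts the definition of $\Zk$.
\end{proof}

\section{Absolute continuity of self-similar measures}\label{sec:ac}

Fix a radial Schwartz function $\varphi$ such that $\widehat\varphi$ is supported in $\{\frac12\le|\xi|\le2\}$ and $\sum_{j\in\mathbb Z}\widehat\varphi(2^j\xi)=1$ for $\xi\ne0$. Self-similarity transfers an estimate at one scale to all finer scales:
\begin{equation}\label{eq:mono}
\|\varphi_t*\nu\|_1\le\|\varphi\|_1\,\|\psi_\delta*\nu\|_1\qquad\text{for }0<t\le\delta .
\end{equation}
Indeed, write $\nu=\sum_wp_wg_w\nu$, with $w\in W_{\log(\delta/t)}$. Then $\|\varphi_t*g_w\nu\|_1=\|\varphi_{t/r_w}*\nu\|_1$. Since $t/r_w\in[\delta,\delta/r_-]$, we have $\varphi_{t/r_w}=\varphi_{t/r_w}*\psi_\delta$, and \eqref{eq:mono} follows.

\begin{prop}\label{prop:cover}
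Let $(\theta_0,\bp_0)$ be good and $\eps\in(0,\frac12)$. There are a neighbourhood $U'\times P'$ of $(\theta_0,\bp_0)$, a set $E'\subset U'$ with $\dim_HE'\le\kappa(m-1)+18\eps$, and $\gamma>0$, such that for all $\theta\in U'\setminus E'$ and $\bp\in P'$,
\begin{equation}\label{eq:besov}
\|\varphi_t*\nu_\theta^\bp\|_1=O_\theta(t^\gamma)\qquad(0<t\le1).
\end{equation}
\end{prop}

\begin{proof}
Take $\Nk$ and $\sigma$ from Proposition \ref{prop:smooth}, with $2(k+\kappa m)\sigma<\eps$. Let $U'\times P'$ be a neighbourhood with compact closure in the interior of $\Nk$. Put
\[
E_n=\{\theta\in U':F_n(\theta,\bp)\ge2\cdot2^{-\sigma n}\text{ for some }\bp\in P'\}.
\]
Choose a $2^{-2\sigma n}$-net in $P'$ with $O(2^{2k\sigma n})$ points, and let $\delta'=\delta2^{-2\sigma n}$. By \eqref{eq:Lip}, for large $n$, every $\theta'$ within $\delta'$ of $E_n$ satisfies $F_n(\theta',\bp)\ge2^{-\sigma n}$ for some $\bp$ in the net. Let $B'\subset\K^m$ be a ball of radius $\rho/4$. Apply Proposition \ref{prop:smooth} on each line parallel to $\K e$. By Fubini's theorem, the $\delta'$-neighbourhood of $E_n\cap B'$ has measure
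\[
O\big(2^{2k\sigma n}\rho^{\kappa(m-1)}\delta^\kappa2^{7\eps n}\big).
\]
Comparing volumes, and using $\rho/\delta=2^{n/2}$, we find that for large $n$ the set $E_n\cap B'$ is covered by at most $(\rho/\delta)^{\kappa(m-1)+16\eps}$ balls of radius $\delta/4$.

Let $n_j=(3/2)^j$, so that the value of $\delta$ for $n_j$ is the value of $\rho$ for $n_{j+1}$. Fix an integer $h$ with $(2/3)^h\le\eps$. Apply the covering bound for $n_{j-h},\dots,n_j$ in turn. It shows that $\bigcap_{i=j-h}^jE_{n_i}$ is covered by
\[
O\big(2^{\kappa mn_{j-h}}\,2^{(\kappa(m-1)+16\eps)(n_{j+1}-n_{j-h})}\big)=O\big(2^{(\kappa(m-1)+18\eps)n_{j+1}}\big)
\]
balls of radius $2^{-n_{j+1}}$. So $E'=\limsup_j\bigcap_{i=j-h}^jE_{n_i}$ has dimension at most $\kappa(m-1)+18\eps$.

Let $\theta\in U'\setminus E'$. For each large $j$ there is $i\in[j-h,j]$ with $\theta\notin E_{n_i}$. By \eqref{eq:mono}, $\|\varphi_t*\nu_\theta^\bp\|_1=O(2^{-\sigma n_{j-h}})$ for $t\le2^{-n_{j+1}}$ and $\bp\in P'$. This is \eqref{eq:besov} with $\gamma=\sigma(2/3)^{h+2}$.
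\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:family}]
By Lemma \ref{lem:small}, Theorem \ref{thm:Hochman} and Proposition \ref{prop:jets}, there is a set $E^0$ of dimension at most $\kappa(m-1)$ such that $(\theta,\bp)$ is good whenever $\theta\notin E^0$ is irreducible and $s>d$. For each $\eps$, cover the good pairs by countably many neighbourhoods from Proposition \ref{prop:cover}, and let $E^\eps$ be the union of the corresponding sets $E'$. Then $E=E^0\cup\bigcap_{l\ge3}E^{1/l}$ has dimension at most $\kappa(m-1)$. For irreducible $\theta\notin E$ and every $\bp$ with $s>d$, the estimate \eqref{eq:besov} holds with some $\gamma>0$.

This estimate gives $|\widehat\nu(\xi)|=O(|\xi|^{-\gamma})$. It also shows that the Littlewood--Paley series of $\nu$ converges in $L^1$, so $\nu$ is absolutely continuous. Suppose that $\|\varphi_t*\nu\|_{q_0}=O(t^{-a})$, and let $1/q=1-\vartheta+\vartheta/q_0$ with $0<\vartheta<1$. H\"older's inequality gives
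\[
\|\varphi_t*\nu\|_q=O(t^{(1-\vartheta)\gamma-\vartheta a}).
\]
If the exponent is positive, the density lies in $W^{\gamma',q}$ for every smaller $\gamma'>0$. We can always take $q_0=2$, $a=d$ and $\vartheta$ small, so $\nu$ is regular. Finally, for $t=2^{-n}$ we have $\|\varphi_t*\nu\|_{q_0}^{q_0}=O(t^{-d(q_0-1)}\sum_D\nu(D)^{q_0})$, where $D$ runs over dyadic cubes of side $t$. So if $\dim_{q_0}\nu=d$, then every $a>0$ is allowed, and we obtain all $q\in(1,q_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Cover $\Sk_d^k$ by countably many analytic charts of the form $(0,1)^k\times V$, where $V$ is a connected chart of $O(d)^k$. Each chart gives a non-degenerate family. Indeed, let $\om\ne\om'$ have longest common prefix $u$, followed by letters $i\ne j$. Then $A_u^{-1}(X(\om)-X(\om'))\to t_i-t_j\ne0$ as $\max_lr_l\to0$.

A tuple $(O_i)$ is reducible exactly when it commutes with a non-scalar symmetric matrix, so the reducible tuples form a real algebraic set. This set contains no component of $O(d)^k$. To see this, choose $O_1$ in the given component with distinct complex eigenvalues. It has finitely many invariant subspaces, and a generic $O_2$ in either component of $O(d)$ preserves none of the non-trivial ones. So the reducible tuples have codimension at least one, and the first assertion follows from Theorem \ref{thm:family} with $\K=\R$.

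For the second assertion take $\K=\C$ and $U=\D_*^k$. The family is non-degenerate for the same reason. The reducible parameters lie in $\R^k$, which has dimension $k\le2k-2$.
\end{proof}

\begin{rem}\label{rem:sharp}
The bound $2k-2$ is attained, for instance, when $t_1/t_2$ is a positive real number. As observed in \cite{SS}, the maps $g_1,g_2$ commute on the complex hypersurface $t_1(1-\lam_2)=t_2(1-\lam_1)$, where $\lam_i=A_i$. In our case this hypersurface has an open piece, relatively compact in $\D_*^k$, on which $|\lam_1|,|\lam_2|>0.9$. For $\bp$ close to $(\frac12,\frac12,0,\dots,0)$ we have $s>2$ on this piece. But $\dim\nu\le H(g_{\om|_n})/(n\chi)$ for each $n$, and the entropy of the random map $g_{\om|_n}$ is at most $\log(n+1)$ at the limiting vector. Fixing a large $n$ and then $\bp$, we see that $\nu$ is singular on the whole piece.
\end{rem}

\section{The range of $L^q$ regularity on the line and the plane}\label{sec:Lq}

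In this section we work in the setting of Theorem \ref{thm:Lq}. The linear parts commute, so $A_w$ takes $n^{O(1)}$ values for $w\in W_n$.

\subsection{Separation from lines}

For $d=2$ we need one more condition. For $h\ge2$, let $\Kk^h$ be the compact set of triples $(\om,\om',\om'')$ with $\om_1=\om_1'\ne\om_1''$ and $\om|_h\ne\om'|_h$. The condition is:
\begin{equation}\label{eq:area}
\begin{gathered}
\text{for each $h$ there is $c>0$ such that, for infinitely many $n$, the triangle}\\
X(\om),X(\om'),X(\om'')\text{ has area at least $c^n$ for all triples in }\Kk^h\cap\Om_n^3.
\end{gathered}
\end{equation}
The signed area is a real-analytic function on $\D_*^k$. It is not identically zero. Indeed, if all linear parts equal $\lam$, then $(X(\om)-X(\om'))/(X(\om)-X(\om''))$ is a holomorphic function of $\lam$ near $0$ with a zero of finite positive order, so it takes non-real values. By Lemma \ref{lem:small} with $\K=\R$, condition \eqref{eq:area} holds outside a set of dimension at most $2k-1$.

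\subsection{The $L^q$ dimension}

A \emph{level $i$ component} of a probability measure is its normalized restriction to a dyadic cube of side $2^{-i}$, rescaled to the unit cube. The cube is chosen at random according to its mass.

\begin{thm}[Hochman {\cite[Theorem 2.8]{HRd}}]\label{thm:inverse}
Given $R,\eps'>0$ and $\ell\in\N$, there is $\delta>0$ such that the following holds for large $n$. If $\mu,\varrho$ are probability measures on $[-R,R]^j$ with $H(\mu*\varrho;n)<H(\mu;n)+\delta n$, then there are subspaces $V_0,\dots,V_n$ of $\R^j$ with this property. Choose $i\in\{0,\dots,n\}$ uniformly, and independent level $i$ components $\mu',\varrho'$. With probability greater than $1-\eps'$, the measure $\varrho'$ gives mass at least $1-\eps'$ to the $\eps'$-neighbourhood of a translate of $V_i$, and
\[
H(\mu';\ell)\ge H(\Pi_i\mu';\ell)+(\dim V_i-\eps')\ell,
\]
where $\Pi_i$ is the orthogonal projection onto $V_i^\perp$.
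\end{thm}

\begin{prop}\label{prop:Lq}
Assume \eqref{eq:sep}, and also \eqref{eq:area} if $d=2$. If $q>1$ and $\sum_ip_i^qr_i^{-d(q-1)}\le1$, then $\dim_q\nu=d$.
\end{prop}

For $d=1$ this is due to Shmerkin \cite{Sh19}. For $d=2$, compare \cite{SU}.

\begin{proof}
For $0\le j\le d$, let $\mathcal L_j$ be the set of linear maps $L:\R^d\to\R^j$ with $LL^t=\Id$. For a probability measure $\Q$ on $\Om$, let $L\Q$ denote the law of $LX$ under $\Q$, and put
\[
K_n(\Q)=\sum_{w\in W_n}\Q[w]\log\frac{\Q[w]}{p_w},\qquad
\Phi_n(\Q,L)=qK_n(\Q)+(q-1)H(L\Q;n).
\]
Let $\phi_j(n)$ be the infimum of $\Phi_n(\Q,L)$ over all $\Q$ and $L\in\mathcal L_j$. For probability vectors $(a_i),(b_i)$, Gibbs' inequality gives
\begin{equation}\label{eq:gibbs}
q\sum_ia_i\log\frac{a_i}{b_i}-(q-1)\sum_ia_i\log a_i\ge-\log\sum_ib_i^q,
\end{equation}
with equality when $a_i$ is proportional to $b_i^q$. Replace $X$ by $g_{\om\st n}(0)$, which costs $O(1)$, and apply \eqref{eq:gibbs} to the masses of dyadic cubes. For given masses, $K_n$ is smallest when $\Q$ and $\PP$ have the same conditional laws in each cube. This gives $\phi_d(n)=-\log\sum_D\nu(D)^q+O(1)$.

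Let $\Q_w$ be the law of $T^{|w|}\om$ under $\Q$ conditioned on $[w]$. From now on, expectations and entropies refer to $\Q$. With $w=\om\st n$, the chain rule gives
\begin{equation}\label{eq:chain}
\begin{aligned}
K_{n+\ell}(\Q)-K_n(\Q)&=\E K_\ell(\Q_w)+O(1),\\
H(L\Q;n+\ell)-H(L\Q;n)&\ge\E H(LO_w\Q_w;\ell)-O(1).
\end{aligned}
\end{equation}
Here we used that appending boundedly many letters changes a relative entropy by $O(1)$. So $\phi_j$ is superadditive up to a constant, and $\tau_j=\lim_n\phi_j(n)/n$ exists. We have $\tau_0=0$ and $\tau_d=(q-1)\dim_q\nu$.

We show that $\tau_j\ge j(q-1)$ for all $j$. Suppose not, let $j\ge1$ be the least exception, and put $\tau=\tau_j$ and $\beta=j(q-1)-\tau>0$. Then
\begin{equation}\label{eq:unsat}
\tau_{j-l}+l(q-1)\ge\tau+\beta\qquad(1\le l\le j).
\end{equation}
Below, $o_\ell(1)$ denotes a quantity that tends to $0$ as $\ell\to\infty$.

\emph{Step 1: convolution gives a gain.} We claim that for all $\eps,R>0$ there is $c>0$ such that, for large $n$, all $\Q$, all $L\in\mathcal L_j$, and all probability measures $\varrho$ on $[-R,R]^j$,
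\begin{equation}\label{eq:gain}
H(\varrho;n)\ge\eps n\quad\Longrightarrow\quad qK_n(\Q)+(q-1)H(\varrho*L\Q;n)\ge(\tau+c)n .
\end{equation}
Suppose this fails. Since $H(\varrho*L\Q;n)\ge H(L\Q;n)-O(1)$, there is a sequence of counterexamples, with $n\to\infty$, for which $\Phi_n=\Phi_n(\Q,L)=\tau n+o(n)$ and $H(\varrho*L\Q;n)=H(L\Q;n)+o(n)$. Apply Theorem \ref{thm:inverse} to $\mu=L\Q$, with $\eps'$ small and $\ell$ large.

If $V_i=\{0\}$, a concentrated component $\varrho'$ has $H(\varrho';\ell')=O(1)$ for $\ell'=\lfloor\log(1/\eps')\rfloor$. Also $H(\varrho;n)/n$ is the average of $H(\varrho';\ell')/\ell'$ up to $o(1)$. So, if $\eps'$ is small, $V_i\ne\{0\}$ for a proportion at least $\eps/3$ of the indices $i$.

The prefix $w=\om\st i$ determines $LX$ up to $O(2^{-i})$. Hence the entropy inequality in Theorem \ref{thm:inverse} gives
\[
H(L\Q;i+\ell)-H(L\Q;i)\ge\E H(\Pi_iLO_w\Q_w;\ell)+(\dim V_i-e_i)\ell-O(1),
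\]
where the numbers $e_i\ge0$ have average $O(\eps')$. The map $\Pi_iLO_w$ can be identified with an element of $\mathcal L_{j-\dim V_i}$. So by \eqref{eq:chain} and \eqref{eq:unsat},
\[
\Phi_{i+\ell}-\Phi_i\ge\big(\tau+\beta\mathbf 1_{\{V_i\ne\{0\}\}}-(q-1)e_i-o_\ell(1)\big)\ell .
\]
The left sides add up to $\ell\Phi_n+O(\ell^2)$. Averaging over $i$ and letting $n\to\infty$, we get $\beta\eps/3\le O(\eps')+o_\ell(1)$. This is false for small $\eps'$ and large $\ell$, so \eqref{eq:gain} holds.

\emph{Step 2: a minimizer has an almost independent prefix.} Fix an integer $M\ge2$. For large $n$ put $N=Mn$, and choose $\Q$ and $L\in\mathcal L_j$ with $\Phi_N\le\phi_j(N)+1$. Write $\om=w\om^*$ with $w=\om\st n$, and put
\[
a=A_w,\qquad y=Lg_w(0),\qquad u_i=\om^*\st i,\qquad\mathcal I=I(w;u_{N-n}\,|\,a).
\]
Thus $LX(\om)=y+LaX(\om^*)$. Let $\Q_a$ be the law of $\om^*$ given $a$. Then
\begin{align*}
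\E K_{N-n}(\Q_w)&=\E K_{N-n}(\Q_a)+\mathcal I,\\
\E H(LO_w\Q_w;N-n)&\ge\E H(LO_w\Q_a;N-n)-\mathcal I-O(1),
\end{align*}
because $a$ determines $O_w$, and $u_{N-n}$ determines $X(\om^*)$ up to $O(2^{-(N-n)})$. By \eqref{eq:chain}, $\Phi_N\ge\Phi_n+\phi_j(N-n)+\mathcal I-O(1)$. Consequently
\begin{equation}\label{eq:indep}
\mathcal I=o(n),\qquad\Phi_n=\tau n+o(n).
\end{equation}

\emph{Step 3: the translation has no entropy at fine scales.} We claim that
\begin{equation}\label{eq:noent}
H(y;N)=H(y;n)+o(n).
\end{equation}
Fix $\eps>0$, take $c$ from Step 1 with $R=r_-^{-2}$, and fix a large integer $\ell$. Let $i$ run over the multiples of $\ell$ in $[0,N-n-\ell]$. Put $y_i=y_{(n+i)}$ and $\Hk_i=(a,y_i,u_i)$. Given $\Hk_i$, after a translation and a dilation by $(r_wr_{u_i})^{-1}$, the variable $LX$ becomes $y'+L'X(\om')$. Here $y'\in[0,R]^j$ is the rescaled $y$, the sequence $\om'$ is the part of $\om^*$ after $u_i$, and $L'\in\mathcal L_j$ is determined by $\Hk_i$. Let $\varrho$ and $\Q'$ be the laws of $y'$ and $\om'$ given $\Hk_i$.

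Given $\Hk_i$, the two summands are determined up to $O(2^{-\ell})$ by $y_{i+\ell}$ and $u_{i+\ell}$ respectively, and these take $O_\ell(1)$ values. By the chain rule,
\[
\sum_iI(y_{i+\ell};u_{i+\ell}\,|\,\Hk_i)\le\mathcal I=o(n).
\]
By Pinsker's inequality, the conditional law of $(y_{i+\ell},u_{i+\ell})$ is therefore within $o(1)$ of the product of its marginals in total variation, on average over $i$ and $\Hk_i$. Also $\Hk_i$ determines $LX$ up to $O(2^{-n-i})$. So, on average over $i$ and for large $n$,
\[
H(L\Q;n+i+\ell)-H(L\Q;n+i)\ge\E H(\varrho*L'\Q';\ell)-O(1),
\]
with a constant independent of $\ell$. Since $\Hk_i$ is a function of $(w,u_i)$, convexity of relative entropy gives $K_{n+i+\ell}(\Q)-K_{n+i}(\Q)\ge\E K_\ell(\Q')-O(1)$.

The quantity $qK_\ell(\Q')+(q-1)H(\varrho*L'\Q';\ell)$ is always at least $\phi_j(\ell)-O(1)$, and \eqref{eq:gain} improves this when $H(\varrho;\ell)\ge\eps\ell$. Hence, on average over $i$,
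\[
\Phi_{n+i+\ell}-\Phi_{n+i}\ge\big(\tau-o_\ell(1)+c\,\Q\{H(\varrho;\ell)\ge\eps\ell\}\big)\ell .
\]
But $\Phi_N-\Phi_n=\tau(N-n)+o(n)$. So the probability on the right has average $o_\ell(1)$ for large $n$, and
\[
\sum_iH(y_{i+\ell}|\Hk_i)\le(\eps+o_\ell(1))N .
\]
The left side is at least $H(y_{N-n}|a,y_0,u_{N-n})-O(\ell)$. This in turn is at least $H(y;N)-H(y;n)-H(a)-\mathcal I-O(\ell)$. Since $H(a)=O(\log n)$ and $\mathcal I=o(n)$, letting $n\to\infty$, then $\ell\to\infty$, then $\eps\to0$ proves \eqref{eq:noent}.

\emph{Step 4: using separation.} Fix $\eps>0$. Group the words $w\in W_n$ into classes according to the value of $(a,y_{(N)})$. We claim that if $M$ is large, then for infinitely many $n$ each class has at most $2^{\eps n}$ elements. For $w$ in a given class, the points $LX(w1^\infty)$ are within $2^{1-N}$ of each other. Take $n=\lfloor n'/C\rfloor$, where $n'$ is one of the integers provided by \eqref{eq:sep} or \eqref{eq:area}, and $C$ is so large that all words of $W_n$ have length at most $n'$.

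If $j=d$, then by \eqref{eq:sep} distinct words of $W_n$ give points $X(w1^\infty)$ at distance at least $2^{-n}c^{n'}$. So for large $M$ each class is a single word.

If $j=1$ and $d=2$, the points $X(w1^\infty)$ of a class lie in a bounded part of a strip of width $2^{1-N}$. Consider the tree of prefixes of the class, and fix $h$. If two branching vertices on one branch were at distance less than $h$, then \eqref{eq:area} would give three of these points spanning a triangle of area at least $4^{-n}c^{n'}$. This is impossible for large $M=M(h)$. So each branch has at most $n'/h+1$ branching vertices, and the class has at most $k^{n'/h+1}$ elements. Taking $h$ large proves the claim.

For these $n$, \eqref{eq:noent} gives $H(w)\le H(y;N)+\eps n+O(\log n)\le H(L\Q;n)+\eps n+o(n)$. Our hypothesis implies $\sum_{w\in W_n}p_w^qr_w^{-d(q-1)}\le1$, and so $\sum_{w\in W_n}p_w^q\le2^{-d(q-1)n}$. By \eqref{eq:indep} and \eqref{eq:gibbs},
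\[
\tau n\ge qK_n(\Q)+(q-1)\big(H(w)-\eps n\big)-o(n)\ge(q-1)(d-\eps)n-o(n).
\]
Since $\eps$ is arbitrary, $\tau\ge d(q-1)$. This contradicts the choice of $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Lq}]
Remove the exceptional set of Theorem \ref{thm:family}, the reducible parameters, and the parameters where \eqref{eq:sep} or, for $d=2$, \eqref{eq:area} fails. The removed set has dimension at most $dk-1$. If \eqref{eq:threshold} holds for $q$, then it holds for some $q_0>q$. So $\dim_{q_0}\nu=d$ by Proposition \ref{prop:Lq}, and the density is in some $W^{\gamma,q}$ by Theorem \ref{thm:family}.

Conversely, suppose that $\nu$ has a density $f\in L^q$. Then $f=\sum_ip_if_i$ with $f_i=r_i^{-d}f\circ g_i^{-1}$, so
\[
\|f\|_q^q\ge\sum_ip_i^q\|f_i\|_q^q=\|f\|_q^q\sum_ip_i^qr_i^{-d(q-1)}.
\]
Equality would mean that the sets $\{f_i>0\}$ are essentially disjoint. Then $H(\om_1|X)=0$, and Theorem \ref{thm:FH} would give $s=\dim\nu=d$. As $s>d$, the inequality is strict, which is \eqref{eq:threshold}.
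\end{proof}

\begin{thebibliography}{99}
\bibitem{BSSS} B. B\'ar\'any, K. Simon, B. Solomyak and A. \'Spiewak, \emph{Typical absolute continuity for classes of dynamically defined measures}, Adv. Math. 399 (2022).
\bibitem{ChS} S. Chandra and B. Solomyak, \emph{Absolute continuity of measures generated by parametrized holomorphic IFS}, arXiv:2612.33104.
\bibitem{CS} E. Corso and P. Shmerkin, \emph{Dynamical self-similarity, $L^q$-dimensions and Furstenberg slicing in $\R^d$}, arXiv:2409.04608.
\bibitem{DR} G. De Philippis and F. Rindler, \emph{On the structure of $\mathcal A$-free measures and applications}, Ann. of Math. 184 (2016).
\bibitem{FH} D.-J. Feng and H. Hu, \emph{Dimension theory of iterated function systems}, Comm. Pure Appl. Math. 62 (2009).
\bibitem{H14} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. 180 (2014).
\bibitem{HRd} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy in $\R^d$}, arXiv:1503.09043.
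\bibitem{KO} A. K\"aenm\"aki and T. Orponen, \emph{Absolute continuity in families of parametrised non-homogeneous self-similar measures}, arXiv:1812.05006.
\bibitem{Kau} R. Kaufman, \emph{On Bernoulli convolutions}, Contemp. Math. 26 (1984).
\bibitem{Kh} O. Khalil, \emph{Exponential mixing via additive combinatorics}, arXiv:2305.00527.
\bibitem{KK24} S. Kittle and C. Kogler, \emph{On absolute continuity of inhomogeneous and contracting on average self-similar measures}, arXiv:2409.18936.
\bibitem{KK26} S. Kittle and C. Kogler, \emph{On $L^p$ density of self-similar measures and Bernoulli convolutions}, arXiv:2611.17277.
\bibitem{Led} F. Ledrappier, \emph{On the dimension of some graphs}, Contemp. Math. 135 (1992).
\bibitem{LV} E. Lindenstrauss and P. Varj\'u, \emph{Random walks in the group of Euclidean isometries and self-similar measures}, Duke Math. J. 165 (2016).
\bibitem{PS} Y. Peres and W. Schlag, \emph{Smoothness of projections, Bernoulli convolutions, and the dimension of exceptions}, Duke Math. J. 102 (2000).
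\bibitem{SSS} S. Saglietti, P. Shmerkin and B. Solomyak, \emph{Absolute continuity of non-homogeneous self-similar measures}, Adv. Math. 335 (2018).
\bibitem{Sh14} P. Shmerkin, \emph{On the exceptional set for absolute continuity of Bernoulli convolutions}, Geom. Funct. Anal. 24 (2014).
\bibitem{Sh19} P. Shmerkin, \emph{On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions}, Ann. of Math. 189 (2019).
\bibitem{ShS1} P. Shmerkin and B. Solomyak, \emph{Absolute continuity of self-similar measures, their projections and convolutions}, Trans. Amer. Math. Soc. 368 (2016).
\bibitem{ShS2} P. Shmerkin and B. Solomyak, \emph{Absolute continuity of complex Bernoulli convolutions}, Math. Proc. Cambridge Philos. Soc. 161 (2016).
\bibitem{SU} P. Shmerkin and S. Usuki, \emph{Markov-driven self-similar measures and non-homogeneous slicing}, arXiv:2611.00962.
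\bibitem{So95} B. Solomyak, \emph{On the random series $\sum\pm\lambda^n$ (an Erd\H{o}s problem)}, Ann. of Math. 142 (1995).
\bibitem{So25} B. Solomyak, \emph{Fourier decay and absolute continuity for typical homogeneous self-similar measures in $\R^d$ for $d\ge3$}, arXiv:2508.14698.
\bibitem{SS} B. Solomyak and A. \'Spiewak, \emph{Absolute continuity of self-similar measures on the plane}, arXiv:2301.10620.
\bibitem{Ts01} M. Tsujii, \emph{Fat solenoidal attractors}, Nonlinearity 14 (2001).
\bibitem{Ts15} M. Tsujii, \emph{On the Fourier transforms of self-similar measures}, Dyn. Syst. 30 (2015).
\end{thebibliography}

\end{document}
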